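\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\dx}{\partial_x}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[White noise for KdV systems on the line]
{Invariant White Noise and a.s. Global Well-Posedness for Coupled KdV Systems on the Real Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
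We construct global dynamics for Hamiltonian coupled KdV systems on the real line with white noise initial data, and we show that the white noise is invariant. The only hypothesis is that three interacting waves never have the same group velocity. This covers the Majda-Biello system for every $\alpha\neq 0,4$. Neither complete integrability nor a Diophantine condition is used.
\end{abstract}

\maketitle

\section{Introduction}

We study the Hamiltonian KdV systems
\begin{equation}\label{sys}
u_t+Au_{xxx}+\dx Q(u,u)=0,\qquad u|_{t=0}=u_0,\qquad (x,t)\in\R\times\R .
\end{equation}
Here $u$ takes values in $\R^d$, $A$ is a real symmetric invertible matrix, and
$Q(u,v)_{j_1}=\sum_{j_2,j_3}c_{\bj}\,u_{j_2}v_{j_3}$, where $c_\bj$ is real and symmetric in $\bj=(j_1,j_2,j_3)$. We abbreviate $Q(u,u)$ to $Q(u)$. After a rotation of $\R^d$, $A=\mathrm{diag}(a_1,\dots,a_d)$. We assume that, whenever $c_\bj\neq0$,
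\begin{equation}\label{ND}
\xi_1+\xi_2+\xi_3=0\ \text{ and }\ a_{j_1}\xi_1^2=a_{j_2}\xi_2^2=a_{j_3}\xi_3^2
\quad\Longrightarrow\quad \xi_1=\xi_2=\xi_3=0
\end{equation}
for real $\xi_i$. Since $\int|u|^2dx$ is conserved, the white noise
``$d\mu=Z^{-1}\exp(-\frac12\int|u|^2dx)\prod_{x\in\R}du(x)$''
is formally invariant. Our goal is to construct the dynamics and prove this invariance.

The main example is the Majda-Biello system \cite{MB} for interacting Rossby waves:
\begin{equation}\label{MB}
\begin{cases}
u_t+u_{xxx}+vv_x=0\\
v_t+\alpha v_{xxx}+(uv)_x=0 .
\end{cases}
\end{equation}
It satisfies our assumptions exactly when $\alpha\neq0,4$. This includes the physical values $0.899$, $0.960$, $0.980$. The assumptions also hold for KdV, for any $Q$ when $A$ is scalar, and for any $Q$ when $d=2$ and $a_2/a_1\notin\{4,\frac14\}$. The last class contains the generic systems of Gear-Grimshaw type \cite{GG}. Such systems are not expected to be integrable in general.

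Let us recall what is known. For $\alpha\in(0,4)\setminus\{1\}$, the system \eqref{MB} has nontrivial three-wave resonances. Oh \cite{OH1} proved that it is globally well-posed in $L^2(\R)$ and that the solution map is not smooth below $L^2(\R)$. On the circle, his local theory requires at least $s>\frac12$, with a threshold that depends on Diophantine properties of $\alpha$. Wang-Yang \cite{WY} recently obtained the matching global theory. In \cite{OH2}, which is our starting point, Oh used Bourgain's method \cite{BO1} to prove invariance of the Gibbs measure on the circle under a Diophantine condition. That measure lives on $H^{\frac12-}(\T)$. It needs an $L^2$-cutoff, which has no meaning in infinite volume.

On the line, the natural equilibrium is the white noise. It is one derivative rougher than the Gibbs measure, and it does not decay. For periodic KdV its invariance is due to Quastel-Valk\'o \cite{QV}, with other proofs in \cite{OH3,OQV}. For KdV on the line it is a theorem of Killip-Murphy-Visan \cite{KMV}, and Zhang-Liu \cite{ZL} have recently shown that their flow is mixing. Both works on the line are built on the Lax operator, which is not available for \eqref{sys}. Without integrability, Bourgain \cite{BO2} and Bringmann-Staffilani \cite{BS} constructed Gibbs dynamics for the defocusing NLS on the line. In that problem the data are continuous functions and the nonlinearity contains no derivative.

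Our problem is critical in two ways. First, for \eqref{MB} with $0<\alpha<4$, the second Picard iterate has variance $\sim|t|$ at every high frequency. Thus the nonlinear part of the solution is no smoother than the noise. Second, scaling suggests that a bump of mass $\int|u|^2=p$ evolves on the time scale $1/p$, and an interval of length $L$ contains bumps with $p\sim\log L$. One therefore expects errors to be amplified by $e^{Ct\log L}$. Our first theorem gives exactly this bound, and our second theorem depends on having the first power of the logarithm.

A \emph{cutoff at level $N$} is an even function $m:\R\to[-1,1]$ with $m=1$ on $[-N,N]$ and $m=0$ outside $[-4N,4N]$. It may be sharp or smooth. On $\T_L=\R/L\Z$, consider
\begin{equation}\label{trunc}
u_t+Au_{xxx}+\dx\, m(D)Q(m(D)u)=0,
\end{equation}
where, for some fixed $\beta\geq2$,
\begin{equation}\label{NL}
N^2\le L\le N^\beta,\qquad N\geq N_0(\beta,A,Q).
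\end{equation}
Let $E$ be the space of $\R^d$-valued trigonometric polynomials on $\T_L$ with frequencies $|\xi|\le4N$. Let $\mu_E$ be the standard Gaussian measure on $(E,\|\cdot\|_{L^2})$, and let $\Phi_t$ be the flow of \eqref{trunc} on $E$. The remaining modes evolve linearly. We use the norm of the symplectic space $\dot H^{-1/2}$, modified at the zero mode:
\[
\|f\|_\HH=\big\|[D]^{-1/2}f\big\|_{L^2(\T_L)},\qquad [\xi]=\max(|\xi|,L^{-1}).
\]

\begin{maintheorem}\label{THM1}
Assume \eqref{ND} and \eqref{NL}. There is a Borel set $\mathcal G\subset\{f\in E:\|f\|_{L^2}\le L\}$ with $\mu_E(\mathcal G^c)\le L^{-4}$ such that
\[
\|\Phi_tf-\Phi_tg\|_\HH\le 2L^{Ct}\|f-g\|_\HH
\qquad\text{for } f,g\in\mathcal G,\ 0\le t\le1 .
\]
The constant $C$ depends only on $A$ and $Q$.
\end{maintheorem}

Now let $u_0$ be a white noise on $\R$. Restrict it to $[-L/2,L/2)$, extend it periodically, and solve \eqref{trunc}. Call the solution $u^{m,L}$. Fix an even function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, with $|\chi^{(n)}|\le C^{n+1}(n!)^2$. Set $\chi_M=\chi(\cdot/M)$.

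\begin{maintheorem}\label{THM2}
Assume \eqref{ND}. There is a measurable map $u_0\mapsto u$, defined $\mu$-a.s., with $u(0)=u_0$ and $u\in C(\R;H^s_{\rm loc}(\R))$ for all $s<-\frac12$, such that the following hold.

\textup{(i)} Let $m_n$ be any cutoffs at levels $N_n\to\infty$, and let $N_n^2\le L_n\le N_n^\beta$ for some $\beta$. Then $u^{m_n,L_n}\to u$ in probability in $C([-T,T];H^s_{\rm loc})$, for all $T<\infty$ and $s<-\frac12$.

\textup{(ii)} $u$ solves \eqref{sys}: for every Schwartz function $\vp$ and every $t$,
\[
(u(t)-u_0,\vp)=\int_0^t(u,A\vp''')\,dt'+\lim_{M\to\infty}\int_0^t\big(Q(\chi_M(D)u),\vp'\big)\,dt'\quad\text{in }L^2(\mu).
\]

\textup{(iii)} The maps $\Psi_t:u_0\mapsto u(t)$ preserve $\mu$. For all $t,t'\in\R$ we have $\Psi_{t+t'}=\Psi_t\circ\Psi_{t'}$ a.s.

In particular, the Majda-Biello system on $\R$ with $\alpha\ne0,4$ is a.s. globally well-posed for white noise data in this sense, and the white noise is invariant.
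\end{maintheorem}

\begin{remark}\rm
The solution is a function of the initial data. No subsequence and no change of probability space is involved. Uniqueness is meant in the sense of (i): all the approximations have the same limit. We do not prove uniqueness among arbitrary distributional solutions, and for KdV we do not identify our flow with that of \cite{KMV}. White noise of any variance is covered by rescaling $Q$. We make no claim for a fixed period, or for $\alpha=4$. For $\alpha=4$ the variance of the second iterate at frequency $\xi$ grows like $|t\xi|^{3/2}$.
\end{remark}

The proof has three steps. First, we expand polynomial observables along the flow, with sharp dependence on the moment $p\sim\log L$. Second, we use these expansions to show that the difference of two solutions solves a linear rough differential equation in $\HH$. Each of $O(\log N)$ modulation scales contributes to its growth rate. The trivial bound per scale is $\log L$, and transversality of the waves reduces it to $O(1)$ on average. This gives Theorem \ref{THM1}. Third, we compare two cutoffs. Their difference is \emph{not} small in $\HH$, even per unit volume, so Gronwall's inequality does not apply. However, a function which is Lipschitz on $\HH$ has a small $L^2$-gradient at high frequencies. By the Gaussian Poincar\'e inequality it hardly depends on those frequencies, and this is enough.

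Several tools come from earlier work. The balance between a logarithmic growth rate and a polynomially small error is as in \cite{BO2,BS}. The splitting of the generator on Wiener chaos follows Gubinelli-Perkowski \cite{GP}. Operator-valued rough paths were used for KdV by Gubinelli \cite{GU}, and our remainder estimates are modelled on Davie \cite{DA} and Bailleul-Gubinelli \cite{BG}. The integration by parts in time is a normal form step as in \cite{BIT}. The weak influence of high frequencies on low ones in $H^{-1/2}$ was studied for periodic KdV, by other means, in \cite{CKSTT}.

Section 2 fixes notation. Section 3 contains the estimates on Wiener chaos. Section 4 contains the frequency decomposition and the linear estimates. We prove Theorem \ref{THM1} in Section 5 and Theorem \ref{THM2} in Section 6. The Appendix proves the probabilistic lemma used in Section 5.

\section{Notation}

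Let $\Z_L=\frac{2\pi}L\Z$, $e_\xi=L^{-1/2}e^{i\xi x}$ and $\widehat f(\xi)=\int_{\T_L}f\,\overline{e_\xi}$. We write $e_{\xi,j}$ for $e_\xi$ times the $j$th unit vector, and $\Pi_J$ for the sharp projection onto frequencies in $J$. Let $S(t)=e^{-tA\dx^3}$ and $\jb x=(1+x^2)^{1/2}$. The pairing $(f,\vp)=\int f\cdot\vp$ is bilinear. A periodic distribution is paired with a function on $\R$ by periodizing the latter. For such test functions we use
$|\vp|_\star=\|\jb x\vp\|_{H^2(\R)}$. This norm controls the $W^{2,1}(\R)$ norm of $\vp$ and the $H^2(\T_L)$ norm of its periodization.

Throughout, \eqref{NL} holds and
\[
p=C_0\log L,
\]
where $C_0$ is a large absolute constant fixed in the Appendix. We take $N_0$ so large that $1\ll p\le N^{1/9}$. Implicit constants depend only on $A$ and $Q$, except in Section 6, where they may also depend on $\beta$. Negative times are handled by replacing $(A,Q)$ with $(-A,-Q)$.

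We only consider triples $\bj$ with $c_\bj\ne0$. The resonance function is
\[
\Omega(\xi_1,\xi_2)=a_{j_1}\xi_1^3+a_{j_2}\xi_2^3+a_{j_3}\xi_3^3,\qquad \xi_3=-\xi_1-\xi_2 .
\]
Condition \eqref{ND} says that $\nabla\Omega\neq0$ away from the origin.

For a time interval $I$, let $I_-$ and $I_+$ be its left and right halves. Let $\mathcal D(I)$ consist of $I$ and all intervals obtained from it by repeated bisection. For bounded matrix-valued functions,
\begin{equation}\label{chen}
\iint_{t_1<t_2,\ t_i\in I}F_1(t_1)F_2(t_2)\,dt_1dt_2=\sum_{I'\in\mathcal D(I)}\Big(\int_{I'_-}F_1\Big)\Big(\int_{I'_+}F_2\Big),
\end{equation}
and likewise with the factors in the opposite order. We also use the elementary bound
\begin{equation}\label{sum}
\sum_{h'=2^{-n}h}(h')^{-1/2}\min\big(M_1^{-3/2},(Mh')^{3/4}\big)\lesssim (M/M_1)^{1/2}.
\end{equation}

\section{White Noise and Wiener Chaos}

We recall some facts on Gaussian measures \cite{BOG,JA}. A polynomial $F$ on $E$ has a chaos decomposition $F=\sum F_r$. Here $F_r=\mathcal I_r(\psi_r)$ is the Wick polynomial of a symmetric tensor $\psi_r\in E_{\mathbb C}^{\otimes r}$, and $\|F_r\|_{L^2}^2=r!\|\psi_r\|^2$. We write $F_\vp(f)=(f,\vp)$, and $\mathcal P_r$ for the polynomials of degree at most $r$. Hypercontractivity gives
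\begin{equation}\label{hyper}
\|F\|_{L^p(\mu_E)}\le\|F\|_*:=\sum_rp^{r/2}\|F_r\|_{L^2(\mu_E)}.
\end{equation}
For a linear map $T$ from $E$ to a Hilbert space, Gaussian concentration gives
\begin{equation}\label{conc}
\big\|\,\|Tf\|\,\big\|_{L^p(\mu_E)}\lesssim\|T\|_{HS}+p^{1/2}\|T\|_{\rm op}.
\end{equation}
For a Lipschitz map $G$ into a Euclidean space, the Poincar\'e inequality reads $\EE\|G-\EE G\|^2\le\EE\|DG\|_{HS}^2$.

The flow $\Phi_t$ conserves the $L^2$ norm, because $Q$ is a gradient. Its vector field is divergence free, because the diagonal entries of the Jacobian in the Fourier basis are odd in $\xi$. Hence $\Phi_t$ is global and preserves $\mu_E$. So does $S(t)$.

For $I=[s,t]$, set $V_IF=F\circ S(-t)\Phi_{t-s}S(s)$. This is an isometry of $L^p(\mu_E)$, and $V_I=V_{I_-}V_{I_+}$. Moreover $\partial_tV_{[s,t]}=V_{[s,t]}\A(t)$, where $\A(t)$ is differentiation along the vector field $-S(-t)\dx m(D)Q(m(D)S(t)f)$. We set
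\[
\A^1_I=\int_I\A(t)\,dt,\qquad \A^2_I=\iint_{t_1<t_2,\ t_i\in I}\A(t_1)\A(t_2)\,dt_1dt_2 .
\]
We have $\A(t)F_\vp=\mathcal I_2(\mathsf v(t)\vp)$, where
\begin{equation}\label{vertex}
\mathsf v(t)e_{\zeta,j_1}=\frac{i\zeta}{L^{1/2}}\sum_{j_2,j_3,\eta}c_\bj\, m(\zeta)m(\eta)m(\zeta+\eta)\,e^{it\Omega(\zeta,\eta)}\,e_{-\eta,j_2}\otimes e_{\zeta+\eta,j_3}.
\end{equation}
The operator $\A(t)$ is antisymmetric in $L^2(\mu_E)$, reverses parity, and raises the degree by at most one. Therefore
\begin{equation}\label{split}
\A=\A_+-\A_+^*,\qquad \A_+(t)\,\mathcal I_r(\psi)=r\,\mathcal I_{r+1}\big((\mathsf v(t)\otimes 1)\psi\big).
\end{equation}
Note that $\|\mathsf v(t)\|\lesssim N^{3/2}$.

For $\zeta\in\Z_L$ with $0<|\zeta|\le4N$, define a measure on $\R$ by
\[
\nu_\zeta(U)=\zeta^2L^{-1}\,\#\{\eta\in\Z_L:\Omega(\zeta,\eta)\in U\}.
\]

\begin{lemma}\label{LEM:count}
For $\ld\geq1$ and $\s\in\R$,
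\[
\nu_\zeta([\s-\ld,\s+\ld])\lesssim\ld^{1/3}(\ld+|\s|)^{2/3},\qquad
\nu_\zeta([-\ld,\ld])\lesssim|\zeta|^{3/2}\ld^{1/2}.
\]
Moreover, $|\Omega(\zeta,\eta)|\gtrsim|\zeta|\eta^2$ for $|\eta|\geq C|\zeta|$.
\end{lemma}

\begin{proof}
Write $\Omega(\zeta,\eta)=\zeta^3P(\eta/\zeta)$. The polynomial $P$ has degree $n\in\{2,3\}$, which gives the last claim. Its real roots are simple, by \eqref{ND} and Euler's identity. Thus, for any $\ld>0$, the set $\{|P-\s|\le\ld\}$ has measure $O(\ld)$ if $\ld+|\s|$ is small, and $O(\ld^{1/n})$ in all cases. So its measure is $O(\ld^{1/3}(\ld+|\s|)^{2/3})$, and it is $O(\ld^{1/2})$ if $\s=0$. Rescaling gives the two bounds with Lebesgue measure in place of counting measure. The sets involved are unions of at most three intervals. Hence passing to $\Z_L$ costs $O(\zeta^2/L)$, which is $O(\min(1,|\zeta|^{3/2}))$ because $L\geq N^2$.
\end{proof}

\begin{lemma}\label{LEM:A}
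Let $|I|=h\le1$.

\textup{(a)} For $F\in\mathcal P_r$ and $n=1,2$,
\[
\|\A^1_IF\|_{L^2}\lesssim r^2h^{1/2}\|F\|_{L^2},\qquad \|\A^n_IF\|_*\lesssim r^4(ph)^{n/2}\|F\|_* .
\]

\textup{(b)} If $\vp$ has frequencies $|\zeta|\le M$, then $\|\int_I\mathsf v\vp\,dt\|\lesssim(Mh)^{3/4}\|\vp\|_{L^2}$. If $M_1\geq\max(CM,1)$, the part of $\int_I\mathsf v\vp\,dt$ that contains a frequency larger than $M_1$ has norm $\lesssim M_1^{-3/2}\|\vp\|_{L^2}$.
\end{lemma}

\begin{proof}
Different values of $\zeta$ in \eqref{vertex} give orthogonal tensors. For each $\zeta$, the squared norm of the time integral is bounded by a finite sum of terms $\int\min(h,|\s|^{-1})^2d\nu_\zeta(\s)$. By Lemma \ref{LEM:count} this is $\lesssim\min(h,(|\zeta|h)^{3/2})$. The frequencies $|\eta|\gtrsim M_1$ contribute at most $CL^{-1}\sum_{|\eta|\gtrsim M_1}\eta^{-4}\lesssim M_1^{-3}$. This proves (b). Together with \eqref{split}, it also proves the bounds on $\A_I^1$.

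By \eqref{chen}, the norm of $\A^2_I$ from $\mathcal P_r\subset L^2$ to $L^2$ is at most
\[
Cr^4\sum_{h'=2^{-n}h}\frac h{h'}\min\big(h',N^3(h')^2\big)\lesssim r^4h\log N\le r^4ph .
\]
This suffices for the components of $\A_I^2$ that do not raise the chaos order. The component $\A_+\A_+$ costs a factor $p$ in $\|\cdot\|_*$, so for it we must remove the logarithm.

On the $r$th chaos, this component is a sum of $r(r+1)$ terms. In each term $\mathsf v(t_2)$ acts on one slot, and then $\mathsf v(t_1)$ acts on one slot of the result. For a given term the output frequencies determine the input frequencies, so it suffices to estimate the image of one basis tensor. The time integral satisfies
\[
\Big|\iint_{t_1<t_2}e^{i(t_1\s_1+t_2\s_2)}\Big|\lesssim\frac{h^2}{\jb{h\s_2}}\Big(\frac1{\jb{h\s_1}}+\frac1{\jb{h(\s_1+\s_2)}}\Big).
\]
By Lemma \ref{LEM:count}, $\int\jb{h(\s_1+\s)}^{-2}d\nu_{\zeta'}(\s_1)\lesssim h^{-1}\jb{h\s}^{2/3}$ uniformly in $\zeta'$. So the image has squared norm at most $Ch^3\sup_\zeta\int\jb{h\s_2}^{-4/3}d\nu_\zeta(\s_2)\lesssim h^2$, as required.
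\end{proof}

The next proposition controls the true nonlinear flow up to time $1/p$.

\begin{proposition}\label{PROP:exp}
Let $|I|=h\le1/p$ and $F\in\mathcal P_2$. Then
\[
\|(V_I-1-\A^1_I-\A^2_I)F\|_{L^p}\lesssim(ph)^{3/2}\|F\|_* .
\]
Consequently, $\|(V_I-1-\A_I^1)F\|_{L^p}\lesssim ph\|F\|_*$ and $\|(V_I-1)F\|_{L^p}\lesssim(ph)^{1/2}\|F\|_*$.
\end{proposition}

\begin{proof}
We treat all degrees $r\geq2$ at once. Let $\mathcal E_I=V_I-1-\A^1_I-\A^2_I$ and $\eps=(ph)^{1/2}\le1$. Let $\rho_r(h)$ be the supremum, over $|I|=h$, of the norm of $\mathcal E_I:(\mathcal P_r,\|\cdot\|_*)\to L^p$. Let $\kappa_r=\sup_{h\le1/p}\rho_r(h)/\eps^3$.

By \eqref{hyper} and Lemma \ref{LEM:A}, $\rho_r(h)\le r^C$. Also
\[
\mathcal E_I=\iiint_{s<t_1<t_2<t_3<t}V_{[s,t_1]}\A(t_1)\A(t_2)\A(t_3)\,dt_1dt_2dt_3,
\]
which gives the crude bound $\kappa_r\le(rN)^C$. From $V_I=V_{I_-}V_{I_+}$ and $\A_I^2=\A^2_{I_-}+\A^2_{I_+}+\A^1_{I_-}\A^1_{I_+}$ we obtain
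\[
\mathcal E_I=V_{I_-}\mathcal E_{I_+}+\mathcal E_{I_-}(1+\A^1_{I_+}+\A^2_{I_+})
+\A^1_{I_-}\A^2_{I_+}+\A^2_{I_-}(\A^1_{I_+}+\A^2_{I_+}).
\]
Since $V_{I_-}$ is an isometry,
\[
\rho_r(h)\le2\rho_r(h/2)+r^C\big(\eps\,\rho_{r+2}(h/2)+\eps^3\big).
\]
Interpolating the two bounds on $\rho_{r+2}$ gives $\rho_{r+2}(h/2)\le r^C\kappa_{r+2}^{2/3}\eps^2$. Hence $\kappa_r\le2^{-1/2}\kappa_r+r^C(1+\kappa_{r+2}^{2/3})$. As $\kappa_r$ is finite, we conclude that
\[
\log(1+\kappa_r)\le C\log r+\tfrac23\log(1+\kappa_{r+2}).
\]
Iterate this from $r=2$. The crude bound shows that $(2/3)^n\log(1+\kappa_{2+2n})\to0$ for fixed $N$. Therefore $\log(1+\kappa_2)\le C\sum_n(2/3)^n\log(2+2n)\lesssim1$.
\end{proof}

\section{Frequency Decomposition and Linear Estimates}

Fix $\bj$. The zero set $\mathcal Z$ of $\Omega$ is a union of at most three lines through the origin. By \eqref{ND} and homogeneity,
\begin{equation}\label{dist}
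|\Omega(\xi)|\sim|\xi|^2\,\mathrm{dist}(\xi,\mathcal Z),\qquad\xi=(\xi_1,\xi_2).
\end{equation}
For a half-open dyadic square $B=J_1\times J_2$, let $\dl$ be its side and let $k=\sup_B|\xi|\geq\dl$. Fix a small $c_0>0$ and consider the condition
\[
\dl k^2\le\max\big(p,\ c_0\inf\nolimits_B|\Omega|\big).
\]
It passes to subsquares, and the maximal squares that satisfy it tile the plane. A \emph{box} is such a maximal square that meets $[-4N,4N]^2$, labelled by its triple $\bj$. Let $\Ld=\Ld_B$ be the power of $2$ with $\dl k^2\le\Ld<2\dl k^2$, and let $J_3=-(J_1+J_2)$. The parent of a box violates the condition, so
\[
p\lesssim\Ld\lesssim N^3,\qquad k\lesssim N,\qquad \dl\gtrsim p/L,\qquad\sup\nolimits_B|\Omega|\lesssim\Ld .
\]
By \eqref{dist}, every box lies within distance $O(\dl)$ of $\mathcal Z$. The family of all boxes is symmetric under $(j_1,\xi_1)\leftrightarrow(j_2,\xi_2)$.

A box is \emph{resonant} if $\dl k^2\le p$; then $\Ld\sim p$. Otherwise it is \emph{nonresonant}; then $\Ld>p$ and $|\Omega|\geq\dl k^2/c_0$ on $B$. In the second case let $\xi^0$ be the center of $B$ and $\theta_i=(\xi_i-\xi^0_i)/\dl$. For small $c_0$ we have $|\Omega|\gtrsim\Ld$ on the complex polydisc $|\theta_i|\le1$. By Cauchy's estimates,
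\begin{equation}\label{sep}
\vartheta:=\frac{\Ld}{i\Omega}=\sum_{n_1,n_2\geq0}b_{n_1n_2}\theta_1^{n_1}\theta_2^{n_2},\qquad|b_{n_1n_2}|\lesssim1,\qquad|\theta_i|\le\tfrac12\ \text{ on }B.
\end{equation}

A box is \emph{thin} if $k\geq C_*\dl$, where $C_*$ is large. A thin box is close to exactly one line of $\mathcal Z$. We say that it is of \emph{type $i$} if that line is $\{\xi_i=0\}$, where $i\in\{1,2,3\}$. A thin box near any other line has no type. For $\{i,i',i''\}=\{1,2,3\}$ we have the transversality property
\begin{equation}\label{trans}
|a_{j_i}\xi_i^2-a_{j_{i'}}\eta_{i'}^2|\gtrsim k^2\quad\text{for }\xi,\eta\in B,\text{ if $B$ is thin and not of type }i''.
\end{equation}
Indeed, on $\mathcal Z$ we have $\sum\xi_i=\sum(a_{j_i}\xi_i^2)\xi_i=0$. If the numbers $a_{j_i}\xi_i^2$ and $a_{j_{i'}}\xi_{i'}^2$ agree there, then either $\xi_{i''}=0$ or all three agree. The second case is excluded by \eqref{ND}. Now \eqref{trans} follows by homogeneity if $C_*$ is large.

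For $y\in E_{\mathbb C}$, define
\[
\omega_B(y)=k^{-1}\big\|[D]^{1/2}\Pi_{J_1}y_{j_1}\big\|_{L^2}^2,\qquad
\omega'_B(y)=k^{-1}\big\|[D]^{1/2}\Pi_{J_2}y_{j_2}\big\|_{L^2}^2 .
\]

\begin{lemma}\label{LEM:weights}
For each $\Ld$,
\[
\sum_{\Ld_B=\Ld}\omega_B(y)\lesssim\|y\|_{L^2}^2,\qquad\text{and}\qquad\sum_B(\dl/k)^{1/4}\omega_B(y)\lesssim\|y\|_{L^2}^2 .
\]
The same bounds hold for $\omega_B'$.
\end{lemma}

\begin{proof}
Fix $\xi_1$. We must sum $[\xi_1]/k$ over the boxes with $\xi_1\in J_1$.

Suppose first that $|\xi_1|\geq C\dl$ with $C$ large. Then the box is within $O(\dl)$ of a line of $\mathcal Z$ other than $\{\xi_1=0\}$. So $k\sim|\xi_1|$, and there are $O(1)$ such boxes for each $\dl$. Both sums are then bounded.

Now suppose that $|\xi_1|<C\dl$, so that $[\xi_1]\lesssim\dl$. For given $\dl$ and a given dyadic size of $k$ there are $O(k/\dl)$ boxes. Together they contribute $O([\xi_1]/\dl)$. If $\Ld$ is fixed, then $\dl$ determines the size of $k$. In the second sum, $\sum_{k\gtrsim\dl}(\dl/k)^{1/4}\lesssim1$. In both cases we are left with $\sum_{\dl\gtrsim[\xi_1]}[\xi_1]/\dl\lesssim1$.
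\end{proof}

For a nonresonant box, we call a power of two $K$ \emph{allowed} if
\[
1\le K\le\min\big((\Ld/p)^{1/2},\,k/\dl\big).
\]
Then $K/\Ld\le1/p$ and $K/\dl\lesssim N^2/p\ll L$. Let $v_i=-3a_{j_i}(\xi_i^0)^2$ for $i=1,2$. Over a time $K/\Ld$, waves in the box move essentially by translation.

\begin{lemma}\label{LEM:transport}
Let $K$ be allowed, let $i\in\{1,2\}$, and let $g$ have frequencies in $J_i$. For each $t_0$ there is $g^\sharp\geq0$ with $\|g^\sharp\|_{L^2}\lesssim\|g\|_{L^2}$ such that
\[
|e^{-ta_{j_i}\dx^3}g(x)|\le g^\sharp\big(x-v_i(t-t_0)\big)\qquad\text{for }|t-t_0|\le K/\Ld .
\]
\end{lemma}

\begin{proof}
We may take $t_0=0$. Let $q$ be $a_{j_i}\xi^3$ minus its linear Taylor polynomial at $\xi_i^0$. On $J_i$ we have $|Kq/\Ld|\lesssim K\dl/k\le1$. Expand $e^{itq}$ in its power series and take $g^\sharp=\sum_n|(Kq(D)/\Ld)^ng|/n!$.
\end{proof}

We close this section with an estimate for linear equations with rough coefficients.

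\begin{lemma}\label{LEM:ODE}
Let $\mathcal M(t)=G(t)+\sum_\Ld\dot Z_\Ld(t)$, $0\le t\le1$, act on a finite dimensional Hilbert space. Here $G$ is continuous, $Z_\Ld$ is $C^1$, and the sum is over finitely many dyadic $\Ld>p$. Let $W_\Ld$ stand for any one of $\Ld Z_\Ld$, $\dot Z_\Ld$ and their adjoints. Suppose that, for all intervals $I\subset[0,1]$ of length $h\le1/p$ and all $y$,
\begin{gather}
\|W_\Ld(t)\|\lesssim(p\Ld)^{1/2},\label{H1}\\
\Big\|\int_IG\,dt\Big\|\lesssim(ph)^{3/4},\label{H2}\\
\sum_{\Ld h\geq1}\Ld^{-1}\int_I\|W_\Ld(t)y\|^2dt\lesssim ph\|y\|^2.\label{H3}
\end{gather}
Then solutions of $\dot y=\mathcal My$ satisfy $\|y(t)\|\le2e^{Cpt}\|y(0)\|$, where $C$ depends only on the implicit constants above.
\end{lemma}

\begin{proof}
Let $\eps=(ph)^{1/2}$, $R^1_I=\int_I\mathcal M$, and $R_I^2=\iint_{t_1<t_2}\mathcal M(t_2)\mathcal M(t_1)$. We claim that $\|R^n_I\|\lesssim\eps^n$ for $n=1,2$.

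Put $F=\sum\dot Z_\Ld$. By \eqref{H1}, $\|\int_IF\|\lesssim\sum_\Ld(p\Ld)^{1/2}\min(h,\Ld^{-1})\lesssim\eps$. With \eqref{H2}, this gives the case $n=1$. By \eqref{chen}, the terms of $R_I^2$ that contain $G$ are bounded by $C\sum_n2^n(2^{-n/2}\eps)^{5/2}\lesssim\eps^2$.

Split $F=F_{\rm lo}+F_{\rm hi}$, where $F_{\rm hi}$ contains the terms with $\Ld h\geq1$. We have $\|F_{\rm lo}\|\lesssim\eps/h$, and the integral of either part over any subinterval of $I$ is $O(\eps)$. So the terms that contain $F_{\rm lo}$ are $O(\eps^2)$. With $t_0=\inf I$, what remains is
\[
\sum_{\Ld,\Ld'\geq1/h}\int_I\dot Z_\Ld(t)\big(Z_{\Ld'}(t)-Z_{\Ld'}(t_0)\big)\,dt .
\]
When $\Ld>\Ld'$ we integrate by parts. The boundary terms, and the terms with $Z_{\Ld'}(t_0)$, add up to at most $C\sum p(\Ld\Ld')^{-1/2}\lesssim\eps^2$. In every other term the derivative falls on the factor with the smaller index. Let $\gamma_\Ld(y)^2$ be the summand in \eqref{H3}, added over the four choices of $W_\Ld$. Tested on $y$ and $y'$, these terms are bounded by
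\[
\sum_{\Ld,\Ld'\geq1/h}\min\Big(\frac{\Ld}{\Ld'},\frac{\Ld'}{\Ld}\Big)^{1/2}\gamma_{\Ld'}(y)\gamma_\Ld(y')\lesssim\eps^2\|y\|\|y'\| .
\]
This proves the claim.

Let $U_I$ be the propagator and $\rho(h)=\sup_{|I|=h}\|U_I-1-R_I^1-R_I^2\|$. From $U_I=U_{I_+}U_{I_-}$ we get
\[
\rho(h)\le\big(2+C\eps+\rho(h/2)\big)\rho(h/2)+C\eps^3 .
\]
Since $\mathcal M$ is bounded, $\rho(h)\le\eps^3$ for very small $h$. Since $2\cdot2^{-3/2}<1$, induction on scales gives $\rho(h)\lesssim\eps^3$ for all $\eps\le c$, where $c$ depends only on the implicit constants. After decreasing $c$, we have $\|U_I\|\le2$ whenever $ph\le c^2$. The lemma follows by iteration.
\end{proof}

\section{Lipschitz Bound in the Symplectic Space}

For a path $X(t)$ in $E$ and a box $B$, set
\[
X_B(t)=\Pi_{J_3}m(D)X_{j_3}(t),\qquad
D_B(t,s)=\Pi_{J_3}m(D)\big(S(-s)X(t+s)-X(t)\big)_{j_3}.
\]
We call $X$ \emph{good} if the following bounds hold with fixed implicit constants. They are required for all $t\in[0,1]$, $x\in\T_L$, $0\le s\le1/\Ld$, and all allowed $K$. Except in (G1), all boxes are nonresonant.

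\begin{itemize}
\item[(G1)] $|X_B(t,x)|\lesssim(p\dl)^{1/2}$.
\item[(G2)] $|D_B(t,s,x)|\lesssim p/k$.
\item[(G3)] If $B$ is thin and not of type 2, and $I\subset[0,1]$ has length $K/\Ld$, then
\[
|I|^{-1}\int_I|X_B(t,x+v_1t)|^2dt\lesssim\dl\,(1+p/K).
\]
\item[(G4)] A \emph{row} $\mathcal R$ is the set of boxes of type 2 with given $\bj$, $J_2$ and $\Ld$. Its boxes have the same $\dl$ and comparable $k$. For every row,
\[
\sum_{B\in\mathcal R}|X_B(t,x)|^2\lesssim k+p\dl .
\]
\item[(G5)] If $B$ is thin and not of type 3, then
\[
\frac\dl K\int_{|x'-x|\le K/\dl}|D_B(t,s,x')|^2dx'\lesssim k^{-2}(1+pK^{-1/4})^2 .
\]
\item[(G6)] If $B$ is of type 3, then $|D_B(t,s,x)|\lesssim pk^{-1}K^{-1/2}$.
\end{itemize}

Each condition bounds a seminorm of $X$. Hence the average of two good paths is good. The following lemma is proved in the Appendix.

\begin{lemma}\label{LEM:good}
The set $\mathcal G$ of $f\in E$ such that $\|f\|_{L^2}\le L$ and $t\mapsto\Phi_tf$ is good satisfies $\mu_E(\mathcal G^c)\le L^{-4}$.
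\end{lemma}

\begin{proof}[Proof of Theorem \ref{THM1}]
Let $f,g\in\mathcal G$. Put $X=\frac12(\Phi_tf+\Phi_tg)$, which is good, and $y(t)=[D]^{-1/2}S(-t)(\Phi_tf-\Phi_tg)$. We identify an operator $H$ on $E_{\mathbb C}$ with the bilinear form $(Hy,y')$. Then $\dot y=\mathsf JH(t)y$, where $\mathsf J=-2\dx[D]^{-1}$ has norm at most $2$ and
\[
(H(t)y,y')=\sum_Bc_\bj\int X_B\,y_B\,y'_B\,dx .
\]
Here $y_B=\Pi_{J_1}m(D)[D]^{1/2}(S(t)y)_{j_1}$, and $y'_B$ is defined from $y'$ in the same way with $J_2$ and $j_2$. From now on $y$ and $y'$ are fixed vectors, independent of time. We write $\omega_B=\omega_B(y)$ and $\omega_B'=\omega_B'(y')$. Thus $y_B$ and $y_B'$ are free waves with $\|y_B\|_{L^2}^2\le k\omega_B$ and $\|y'_B\|_{L^2}^2\le k\omega_B'$.

For a scalar function $\phi$, let $T_B(\phi)$ be the form $c_\bj\int\phi\, y_By'_B\,dx$. For nonresonant $B$, let $T_B^\vartheta(\phi)$ be the same form with the multiplier $\vartheta(\xi_1,\xi_2)$ of \eqref{sep} inserted. By \eqref{sep}, $T^\vartheta_B$ is a series of forms $T_B$ in which $y_B$ and $y_B'$ are replaced by free waves whose norms are smaller by the factors $2^{-n_1}$ and $2^{-n_2}$. Within a row, the modified $y_B'$ is still independent of $B$. So every bound on $T_B$ proved below also holds for $T_B^\vartheta$.

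Let $B$ be nonresonant, and put $\overline D_B(t)=\Ld\int_0^{1/\Ld}D_B(t,s)\,ds$. Then
\[
(\partial_t+a_{j_3}\dx^3)(X_B+\overline D_B)=\Ld\, D_B(t,1/\Ld).
\]
It follows that $T_B(X_B)=\dot Z_B+G_B$, where
\[
Z_B=\Ld^{-1}T_B^\vartheta(X_B+\overline D_B),\qquad
G_B=-T_B(\overline D_B)-T^\vartheta_B\big(D_B(t,1/\Ld)\big).
\]
For resonant $B$, put $Z_B=0$ and $G_B=T_B(X_B)$. Let $Z_\Ld=\sum_{\Ld_B=\Ld}Z_B$ and $G=\sum_BG_B$.

We verify the hypotheses of Lemma \ref{LEM:ODE}. The constant factor $\mathsf J$ is harmless. The forms $Z_\Ld$ are symmetric, so $Z_\Ld^*y=\overline{Z_\Ld\overline y}$, and the adjoints need no separate treatment.

\smallskip
\noindent$\bullet$ {\bf Step 1:} Bounds at fixed time.

We have $|T_B(\phi)|\lesssim k\|\phi\|_{L^\infty}(\omega_B\omega_B')^{1/2}$. By (G1) and (G2),
\begin{equation}\label{triv}
|T_B(X_B)|\lesssim(p\Ld\,\omega_B\omega_B')^{1/2},\qquad|T_B(D_B)|\lesssim p\,(\omega_B\omega_B')^{1/2}.
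\end{equation}
With Lemma \ref{LEM:weights}, this gives \eqref{H1}. It also gives $\|\sum_{\Ld_B=\Ld}G_B\|\lesssim p$ for every $\Ld$.

Now fix $I$ of length $h\le1/p$. For a nonresonant box with $\Ld h\geq1$, let $K=K_B$ be the largest power of two not exceeding $\min((\Ld h)^{1/2},k/\dl)$. It is allowed, and $K^{-1/4}\lesssim(\Ld h)^{-1/8}+(\dl/k)^{1/4}$. There are $O(\log N)$ values of $\Ld$. So Lemma \ref{LEM:weights} gives, for the sum over these boxes,
\begin{equation}\label{key}
\sum_{\Ld_Bh\geq1}(1+pK_B^{-1/4})\,\omega_B\lesssim(\log N+p)\|y\|^2\lesssim p\|y\|^2,
\end{equation}
and likewise for $\omega'_B$. We cover $I$ by subintervals $I'$ of length $K/\Ld$, with total length at most $2h$.

\smallskip
\noindent$\bullet$ {\bf Step 2:} Proof of \eqref{H2}.

We claim that, for the boxes in \eqref{key} and each $s\le1/\Ld$,
\begin{equation}\label{second}
\int_{I'}\int|D_B(t,s)\,y_B\,y_B'|\,dx\,dt\lesssim|I'|\,(1+pK^{-1/4})(\omega_B\omega_B')^{1/2}.
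\end{equation}
If $B$ is not thin, then $K\lesssim1$ and this follows from (G2). If $B$ is of type 3, it follows from (G6).

Otherwise $|v_1-v_2|\sim k^2$ by \eqref{trans}. Let $g_1^\sharp$ and $g_2^\sharp$ be the majorants of $y_B$ and $y_B'$ on $I'$ from Lemma \ref{LEM:transport}. Partition $\T_L$ into arcs $\Gamma$ of length $\sim K/\dl\sim k^2|I'|$, and let $\Gamma^*$ be a large fixed dilate of $\Gamma$. By (G5),
\[
\|D_B\|_{L^2(I'\times\Gamma)}\lesssim|I'|\,(1+pK^{-1/4}).
\]
The change of variables $(t,x)\mapsto(x-v_1(t-t_0),\,x-v_2(t-t_0))$ gives
\[
\|y_By_B'\|_{L^2(I'\times\Gamma)}\lesssim k^{-1}\|g_1^\sharp\|_{L^2(\Gamma^*)}\|g_2^\sharp\|_{L^2(\Gamma^*)} .
\]
Multiplying these bounds and summing over $\Gamma$ by Cauchy-Schwarz proves \eqref{second}.

By \eqref{second} and \eqref{key}, these boxes contribute $O(ph)$ to $\|\int_IG\|$. The other boxes have $p\lesssim\Ld\lesssim1/h$. By Step 1 they contribute $O(ph\log\frac2{ph})$. This proves \eqref{H2}.

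\smallskip
\noindent$\bullet$ {\bf Step 3:} Proof of \eqref{H3}.

The parts of $\Ld Z_\Ld$ and $\dot Z_\Ld$ that involve $D_B$ have norm $O(p)$. They contribute at most $Chp^2\sum_{\Ld>p}\Ld^{-1}\lesssim ph$. It remains to consider $\sum T_B(X_B)$, summed over the nonresonant boxes with $\Ld_B=\Ld$. Write this sum as $W^{(1)}+W^{(2)}$, where $W^{(2)}$ contains the boxes of type 2.

We have $|T_B(X_B)|\lesssim\|X_By_B\|_{L^2}(k\omega'_B)^{1/2}$. By Cauchy-Schwarz and Lemma \ref{LEM:weights},
\[
\|W^{(1)}y\|^2\lesssim\sum_Bk\|X_By_B\|_{L^2}^2 .
\]
For thin boxes, Lemma \ref{LEM:transport} and (G3) give
\[
\int_{I'}\|X_By_B\|_{L^2}^2\,dt\lesssim|I'|\,\dl\,(1+p/K)\,k\omega_B .
\]
For the other boxes the same bound follows from (G1). Hence
\[
\int_I\|W^{(1)}y\|^2dt\lesssim h\Ld\sum_B(1+p/K_B)\,\omega_B .
\]

Within a row $\mathcal R$, the function $y_B'=y'_{\mathcal R}$ does not depend on $B$. By (G4),
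\[
\Big|\sum_{B\in\mathcal R}T_B(X_B)\Big|\lesssim(k+p\dl)^{1/2}\Big(\sum_{B\in\mathcal R}k\omega_B\Big)^{1/2}\|y'_{\mathcal R}\|_{L^2}.
\]
For fixed $\Ld$ there are $O(1)$ rows for each $\dl$, and $[\xi_2]\lesssim\dl$ on them. Summing a geometric series gives $\sum_{\mathcal R}\dl^{-1}\|y'_{\mathcal R}\|_{L^2}^2\lesssim\|y'\|^2$. Therefore, at each time,
\[
\|W^{(2)}y\|^2\lesssim\sum_B\dl\,(k+p\dl)\,k\omega_B\lesssim\Ld\sum_B(1+p/K_B)\,\omega_B .
\]
Now \eqref{H3} follows from \eqref{key}. Lemma \ref{LEM:ODE} yields the theorem, since $p=C_0\log L$.
\end{proof}

\section{Global Well-Posedness and the Invariance of the White Noise}

Choose $T_\beta\in(0,1]$, nonincreasing in $\beta$, such that the Lipschitz constant in Theorem \ref{THM1} is at most $2N^{1/100}$ for $t\le T_\beta$. We first change the cutoff and then the period.

\begin{proposition}\label{PROP:cutoff}
Let $m$ and $\widetilde m$ be cutoffs at level $N$. For $|t|\le T_\beta$,
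\[
\big\|\big(u^{m,L}(t)-u^{\widetilde m,L}(t),\vp\big)\big\|_{L^2(\mu)}\lesssim N^{-1/30}|\vp|_\star .
\]
\end{proposition}

\begin{proof}
A tilde marks the objects built from $\widetilde m$. Let $t>0$, $M=N^{1/3}$, $n=\lceil N^{1/9}\rceil$ and $h=t/n$. Then $h\le N^{-1/9}\le1/p$.

\smallskip
\noindent$\bullet$ {\bf Step 1:} One time step at low frequencies.

Let $\phi$ have frequencies $|\zeta|\le M$ and $\|\phi\|_{L^2}=1$. We claim that
\begin{equation}\label{onestep}
\|(\Phi_hf-\widetilde\Phi_hf,\phi)\|_{L^2(\mu_E)}\lesssim p^2N^{-1/6}.
\end{equation}
After replacing $\phi$ by $S(-h)\phi$, we must bound $(V_I-\widetilde V_I)F_\phi$ for $I=[0,h]$. The remainders in Proposition \ref{PROP:exp} are $O(p^2h^{3/2})$, which is acceptable.

Let $I'\subset I$ and let $c>0$ be small. By Lemma \ref{LEM:A}(b), both $\A^1_{I'}F_\phi$ and $\widetilde\A^1_{I'}F_\phi$ equal $F^\flat+O_{L^2}(N^{-3/2})$. Here $F^\flat$ is their common part with frequencies at most $cN$, and $\|F^\flat\|_{L^2}\lesssim|I'|^{1/2}$. This handles the first-order terms.

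The lowering parts of $\A$ and $\widetilde\A$ agree on $F^\flat$. By Lemma \ref{LEM:A}(b), the time integrals of the raising parts differ on $F^\flat$ by $O(N^{-3/2}\|F^\flat\|_{L^2})$. We may also estimate each product below separately by Lemma \ref{LEM:A}. For $|I'|=h'$ these two estimates give
\[
\big\|\big(\A^1_{I'_-}\A^1_{I'_+}-\widetilde\A^1_{I'_-}\widetilde\A^1_{I'_+}\big)F_\phi\big\|_{L^2}\lesssim(h')^{1/2}\min\big(N^{-3/2},(Mh')^{3/4}\big).
\]
By \eqref{chen} and \eqref{sum}, $\|(\A_I^2-\widetilde\A^2_I)F_\phi\|_{L^2}\lesssim N^{-1/3}$. This proves \eqref{onestep}. Since $\sum_{|\xi|\le M}[\xi]^{-1}\lesssim Lp$, we obtain
\begin{equation}\label{onestep2}
\big\|\Pi_{[-M,M]}(\Phi_h-\widetilde\Phi_h)\big\|_{L^2(\mu_E;\HH)}\lesssim p^{5/2}N^{-1/6}L^{1/2}.
\end{equation}

\smallskip
\noindent$\bullet$ {\bf Step 2:} Averaging out the high frequencies.

Let $1\le M_0\le8N$ and $0\le s\le t$. Put $G=\Pi_{[-M_0,M_0]}\Phi_s$. As a map from $(\mathcal G,\|\cdot\|_\HH)$ to $L^2$, it is Lipschitz with constant $\Theta=2N^{1/100}M_0^{1/2}$.

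Kirszbraun's theorem \cite{KI} states that a Lipschitz map from a subset of a Euclidean space to a Euclidean space extends to the whole space with the same constant. We extend $G|_{\mathcal G}$ in this way and compose with the nearest point projection onto the $L^2$-ball of radius $L$. This gives a $\Theta$-Lipschitz map $G_1:E\to\Pi_{[-M_0,M_0]}E$ that equals $G$ on $\mathcal G$. Since $\mu_E(\mathcal G^c)\le L^{-4}$, we have $\|G-G_1\|_{L^2(\mu_E;L^2)}\lesssim1$.

Let $G_2$ be the average of $G_1$ over the modes $|\xi|>M$. It is a $\Theta$-Lipschitz function of $\Pi_{[-M,M]}f$ in the $\HH$ norm. The derivative of $G_1$ in the high modes has norm at most $\Theta M^{-1/2}$ as an operator on $L^2$, and it has rank $O(M_0L)$. The Poincar\'e inequality in the high modes therefore gives
\[
\|G-G_2\|_{L^2(\mu_E;L^2)}\lesssim1+\Theta\,(M_0L/M)^{1/2}\lesssim M_0L^{1/2}N^{\frac1{100}-\frac16}.
\]
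Both $\Phi_h$ and $\widetilde\Phi_h$ preserve $\mu_E$. So we may replace $G$ by $G_2$ at this cost and then apply \eqref{onestep2}. We get
\begin{equation}\label{defect}
\|G\circ\Phi_h-G\circ\widetilde\Phi_h\|_{L^2(\mu_E;L^2)}\lesssim p^{5/2}M_0L^{1/2}N^{\frac1{100}-\frac16}.
\end{equation}

\smallskip
\noindent$\bullet$ {\bf Step 3:} Summation.

Write
\[
\Phi_t-\widetilde\Phi_t=\sum_{i=0}^{n-1}\big(\Phi_{t-(i+1)h}\circ\Phi_h-\Phi_{t-(i+1)h}\circ\widetilde\Phi_h\big)\circ\widetilde\Phi_{ih}.
\]
Apply \eqref{defect} to each term, and note that $\frac19+\frac1{100}-\frac16<-\frac1{30}$. For $w=\Phi_tf-\widetilde\Phi_tf$ we obtain
\[
L^{-1}\sum_{|\xi|\le M_0}\EE|\widehat w(\xi)|^2\lesssim M_0^2N^{-1/15}.
\]
The law of $w$ is translation invariant, so its Fourier coefficients at distinct frequencies are orthogonal in $L^2(\mu_E)$. The periodization of $\vp$ has Fourier coefficients $O(L^{-1/2}\jb\xi^{-2}|\vp|_\star)$. Summing over dyadic $M_0$ finishes the proof.
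\end{proof}

\begin{lemma}\label{LEM:period}
Let $N^{20}\le L\le\widetilde L\le N^\beta$. For $|t|\le1$,
\[
\big\|\big(u^{\chi_N,L}(t)-u^{\chi_N,\widetilde L}(t),\vp\big)\big\|_{L^2(\mu)}\lesssim N^{-1/4}|\vp|_\star .
\]
\end{lemma}

\begin{proof}
Regard $z=\chi_N(D)u^{\chi_N,L}$ and $\widetilde z=\chi_N(D)u^{\chi_N,\widetilde L}$ as bounded functions on $\R$. Their difference satisfies
\[
(z-\widetilde z)(t)=z_{\rm lin}(t)-\int_0^tS(t-t')\dx\chi_N(D)^2Q(z+\widetilde z,z-\widetilde z)\,dt'.
\]
Here $z_{\rm lin}$ is $S(t)\chi_N(D)$ applied to the difference of the two periodized noises. That difference vanishes on $|x|<L/2$.

For $0\le t\le1$, $i\in\{1,2\}$ and $0\le j\le4$, the kernel of $\dx^jS(t)\chi_N(D)^i$ is bounded by
\[
CN^{1+j}\inf_n\,(n!)^2(CN^2/|x|)^n\lesssim N^{1+j}\exp(-c|x|^{1/2}/N).
\]
This follows from $n$ integrations by parts and the bounds on $\chi^{(n)}$. Let $\varpi(x)=\exp(-c|x|^{1/2}/(4N))$. Since $\varpi(x)\le\varpi(x')/\varpi(x-x')$, Gronwall's inequality gives
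\[
\|\varpi(z-\widetilde z)(t)\|_{L^\infty}\le\sup_{0\le t'\le1}\|\varpi z_{\rm lin}(t')\|_{L^\infty}\,
\exp\Big(CN^4\int_0^1\big(\|z\|_{L^\infty}+\|\widetilde z\|_{L^\infty}\big)dt'\Big).
\]

By the kernel bound, $z_{\rm lin}$, $\partial_tz_{\rm lin}$, $\dx z_{\rm lin}$ and $\partial_t\dx z_{\rm lin}$ have standard deviation at most $N^C\exp(-c(L/2-|x|)_+^{1/2}/(2N))$. Apply the Sobolev inequality on unit squares in $(t,x)$ and sum with the weight $\varpi$. Since $L\geq N^{20}$, this gives $\EE\sup_{t'}\|\varpi z_{\rm lin}\|_{L^\infty}\lesssim e^{-c'N^9}$. By invariance and the standard bound for Gaussian maxima,
\[
\EE\|z(t')\|_{L^\infty}+\EE\|\widetilde z(t')\|_{L^\infty}\lesssim(N\log\widetilde L)^{1/2}\lesssim N.
\]
So, outside an event of probability $O(1/N)$, the time integral above is at most $N^2$ and $|z-\widetilde z|\le e^{-N}$ on $|x|\le N^2$.

By H\"older's inequality and the Gaussian law of each solution, the exceptional event contributes $O(N^{-1/4}|\vp|_\star)$. The region $|x|>N^2$ contributes $O(N^{1/2}\int_{|x|>N^2}|\vp|)=O(N^{-1/2}|\vp|_\star)$. Finally, pairing either solution with $(1-\chi_N(D))\vp$ gives $O(N^{-1}|\vp|_\star)$.
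\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
\noindent$\bullet$ {\bf Step 1:} Convergence for short times.

For large dyadic $N$, let $u_N=u^{\chi_N,N^{20}}$. To pass from $u_N$ to $u_{2N}$, first change the period by Lemma \ref{LEM:period}. Then change the cutoff by Proposition \ref{PROP:cutoff}; note that $\chi_N$ and $\chi_{2N}$ are both cutoffs at level $N$. The errors are summable. So for $|t|\le T_{21}$, $(u_N(t),\vp)$ converges in $L^2(\mu)$ at the rate $N^{-1/30}|\vp|_\star$. Call the limit $(u(t),\vp)$.

Now let $m$, $N$, $L$ be arbitrary, subject to \eqref{NL}. Let $N_*$ be the largest dyadic number with $N_*\le N$ and $N_*^{20}\le L$. Then $N_*\geq N^{1/10}/2$ and $L\le N_*^{\beta'}$, where $\beta'=\max(\beta,20)+1$. On $\T_L$, use Proposition \ref{PROP:cutoff} to pass from $m$ to $\chi_N$, and then down through the dyadic levels to $\chi_{N_*}$. Then reduce the period to $N_*^{20}$ by Lemma \ref{LEM:period}. This gives
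\begin{equation}\label{rate}
\|(u^{m,L}(t)-u(t),\vp)\|_{L^2(\mu)}\lesssim N^{-1/300}|\vp|_\star,\qquad|t|\le T_{\beta'}.
\end{equation}
Both terms on the left are Gaussian. By interpolation, \eqref{rate} holds in every $L^q(\mu)$, $q<\infty$, with a smaller positive exponent.

\smallskip
\noindent$\bullet$ {\bf Step 2:} All times, and the group property.

Let $u^n=u^{m_n,L_n}$ be as in (i). Let $\Psi^n_t$ act on the white noise on $\R$ by evolving its Fourier coefficients on $[-L_n/2,L_n/2)$ under \eqref{trunc}, and leaving the noise outside this interval unchanged. This flow preserves $\mu$. So $U^n_tF=F\circ\Psi^n_t$ defines a unitary group on $L^2(\mu)$. Moreover $U_t^nF_\vp-(u^n(t),\vp)\to0$ in $L^2(\mu)$, because $\vp$ decays.

By \eqref{rate}, $U_t^ne^{iF_\vp}$ converges for real $\vp$ and $|t|\le T_{\beta'}$. These exponentials span a dense subspace. Hence $U^n_t$ converges strongly for such $t$, to a limit $U_t$ that does not depend on the sequence. Writing $U^n_t=(U^n_{t/j})^j$ extends this to all $t\in\R$, and $U_{t+t'}=U_tU_{t'}$.

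In particular, $(u^n(t),\vp)$ converges in $L^2(\mu)$ for every $t$. The limits define a white noise $u(t)=\Psi_tu_0$. We have $U_tF=F\circ\Psi_t$ for exponentials, and hence for all $F\in L^2(\mu)$. This proves (iii).

\smallskip
\noindent$\bullet$ {\bf Step 3:} Convergence of paths.

Fix $q<\infty$, and let $n$ be so large that $p\geq q$. Proposition \ref{PROP:exp} and the bound $\|(S(h)-1)\phi\|_{L^2}\lesssim |h|^{1/2}\|\phi\|_{H^2}$ give
\[
\|(u^n(h)-u^n(0),\vp)\|_{L^q}\lesssim p\,h^{1/2}|\vp|_\star .
\]
Let $h>0$ be small and let $C_q$ be large. If $N_n\le h^{-C_q}$, then $p\lesssim_q\log(1/h)$. Otherwise, use the $L^q$ form of \eqref{rate} to replace $u^n$ by $u_N$ with $N\sim h^{-C_q}$, at a cost $O(h|\vp|_\star)$. In both cases, stationarity gives
\[
\|(u^n(t+h)-u^n(t),\vp)\|_{L^q}\lesssim_qh^{1/3}|\vp|_\star\qquad\text{for all }t.
\]
Take $\vp=\psi e^{i\xi x}$ with $\psi\in C_c^\infty$. The left side is then $O(\min(1,h^{1/3}\jb\xi^2))$. If $s+2\eps<-\frac12$ and $0<\eps<1$, it follows that
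\[
\|\psi\,(u^n(t+h)-u^n(t))\|_{L^q(\mu;H^s)}\lesssim_{q,\psi}h^{\eps/3}.
\]
For large $q$, Kolmogorov's criterion bounds a H\"older norm of $\psi u^n$ on $[-T,T]$, uniformly in $n$. At each fixed time, $\psi u^n(t)$ converges in $L^2(\mu;H^s)$, by Step 2 and dominated convergence in $\xi$. These two facts give a continuous version of $u$ and prove (i).

\smallskip
\noindent$\bullet$ {\bf Step 4:} The equation.

By (iii) it suffices to consider $0\le t\le T_{21}$. Let
\[
\mathcal R_M(u,\vp)=(u(t)-u(0),\vp)-\int_0^t\Big[(u,A\vp''')+\big(Q(\chi_M(D)u),\vp'\big)\Big]dt'.
\]
We must show that $\mathcal R_M(u,\vp)\to0$ in $L^2(\mu)$. Put $\vp_M=\chi_{\sqrt M}(D)\vp$. Every Schwartz seminorm of $\vp-\vp_M$ decays faster than any power of $M$. Since $u(t')$ is a white noise, $\mathcal R_M(u,\vp-\vp_M)\to0$.

Take a dyadic $N\sim M^{C_1}$. The $L^4$ form of \eqref{rate} bounds $\chi_M(D)(u-u_N)(t',x)$ by $(M\jb x)^CN^{-c}$. So $\mathcal R_M(u,\vp_M)-\mathcal R_M(u_N,\vp_M)\to0$ if $C_1$ is large. By \eqref{trunc},
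\[
\mathcal R_M(u_N,\vp_M)=\int_0^tF(u_N(t'))\,dt',\qquad F(f)=\big(Q(\chi_N(D)f)-Q(\chi_M(D)f),\vp_M'\big).
\]

Let $F^h=\int_0^hF\circ S(t')\,dt'$. It lies in the second chaos. Its kernel involves only $|\zeta|\le2\sqrt M$ and $|\eta|\gtrsim M$. There the phase $\Omega(\zeta,\eta)-a_{j_1}\zeta^3$ has size $\gtrsim|\zeta|\eta^2$. As in Lemma \ref{LEM:A}(b),
\[
\|F^h\|_{L^2}\lesssim_\vp\min\big(M^{-3/2},(\sqrt Mh)^{3/4}\big).
\]
For $I=[s,s+h]$, let $\Xi_I=F^h(u_N(s))$. Then
\[
\Xi_{I_-}+\Xi_{I_+}-\Xi_I=F^{h/2}\big(u_N(s+\tfrac h2)\big)-F^{h/2}\big(S(\tfrac h2)u_N(s)\big).
\]
By Proposition \ref{PROP:exp}, this has $L^2(\mu)$ norm $\lesssim p^{3/2}h^{1/2}\|F^{h/2}\|_{L^2}$. For $h>1/p$ the same bound is trivial. The integral $\int_0^tF(u_N)\,dt'$ equals $\Xi_{[0,t]}$ plus the sum of these differences over $I\in\mathcal D([0,t])$. By \eqref{sum}, it is $O(p^{3/2}M^{-1/4})$ in $L^2(\mu)$. Since $p\sim\log M$, this tends to $0$, which proves (ii).
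\end{proof}

\section{Appendix}

We prove Lemma \ref{LEM:good}. Let $X(t)=\Phi_tf$. Write each of (G1)--(G6) as a bound on a seminorm, taking square roots where needed.

It suffices to prove each bound in $L^p(\mu_E)$ for fixed values of the parameters. To see this, note that $\dim E\lesssim L^{3/2}$, so $\|f\|_{L^2}\le L$ outside a set of measure $e^{-L}$. On this event, conservation of the $L^2$ norm shows that all the seminorms are $L^C$-Lipschitz in $t$, $s$, $x$ and the position of $I$. All the right-hand sides are at least $L^{-1}$. So it is enough to check $L^{C_2}$ inequalities, where $C_2$ is an absolute constant. A random variable exceeds $e$ times its $L^p$ norm with probability at most $e^{-p}=L^{-C_0}$. We take $C_0=C_2+5$.

By invariance we may shift the time $t$, or the left endpoint of $I$, to $0$. We have $X_B(0,x)=F_\phi(f)$, where $\phi$ has frequencies in $-J_3$ and $\|\phi\|^2_{L^2}\lesssim\dl$.

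\smallskip
\noindent$\bullet$ {\bf (G1) and (G4).}
Both follow from \eqref{conc}. For (G4), a row has $O(k/\dl)$ boxes, and their intervals $J_3$ have bounded overlap. So the map $f\mapsto(X_B(0,x))_{B\in\mathcal R}$ has squared Hilbert-Schmidt norm $O(k)$ and squared operator norm $O(\dl)$.

\smallskip
\noindent$\bullet$ {\bf (G2) and (G6).}
We have $D_B(0,s,x)=(V_{[0,s]}-1)F_\phi$. Let $Y(x)=\A^1_{[0,s]}F_\phi$, which lies in the second chaos. Since $s\le1/\Ld$, Proposition \ref{PROP:exp} gives
\begin{equation}\label{DB}
\|D_B\|_{L^p}\lesssim p\Big(\frac\dl\Ld\Big)^{1/2}\le\frac pk,\qquad
\|D_B-Y\|_{L^p}\lesssim\frac pk\Big(\frac p\Ld\Big)^{1/2}\le\frac p{kK}.
\end{equation}
The first bound is (G2). If $B$ is of type 3, then $\phi$ has frequencies $O(\dl)$. Lemma \ref{LEM:A}(b) and \eqref{hyper} then give
\[
\|Y\|_{L^p}\lesssim p\,(\dl/\Ld)^{3/4}\dl^{1/2}\le pk^{-1}(\dl/k)^{1/2}.
\]
Together with \eqref{DB} and $K\le k/\dl$, this is (G6).

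\smallskip
\noindent$\bullet$ {\bf (G3).}
Let $I=[0,K/\Ld]$. By Proposition \ref{PROP:exp}, replacing $X(t)$ by $S(t)f$ changes $X_B(t,x+v_1t)$ in $L^p$ by at most $Cp(\dl K/\Ld)^{1/2}$. This is $\lesssim(\dl p/K)^{1/2}$, because $K^2\le\Ld/p$.

After this replacement we have a linear map from $E$ to $L^2(I)$:
\[
f\longmapsto L^{-1/2}\sum_{\xi\in J_3}m(\xi)\widehat f_{j_3}(\xi)\,e^{i\xi x}e^{it(a_{j_3}\xi^3+v_1\xi)} .
\]
Its squared Hilbert-Schmidt norm is $O(\dl|I|)$. By \eqref{trans}, the time frequencies are separated by $\gamma\gtrsim k^2/L$. For $\gamma$-separated real numbers $\ld_n$, the Montgomery-Vaughan inequality \cite{MV} states that
\[
\int_I\Big|\sum b_ne^{i\ld_nt}\Big|^2dt\le(|I|+2\pi/\gamma)\sum|b_n|^2.
\]
So the squared operator norm is $\lesssim|I|/L+k^{-2}\lesssim k^{-2}\sim\dl|I|/K$. Now (G3) follows from \eqref{conc}.

\smallskip
\noindent$\bullet$ {\bf (G5).}
Let $\ell=K/\dl$ and $\mathcal K=L^2([x-\ell,x+\ell])$, regarded as a real Hilbert space. By \eqref{DB} and Minkowski's inequality, we may replace $D_B$ by $Y$. Write $Y=\mathcal I_2(\psi)$ with $\psi\in E\otimes E\otimes\mathcal K$ symmetric in the first two slots. By Lemma \ref{LEM:A}(a),
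\[
\EE\|Y\|_{\mathcal K}^2=2\|\psi\|^2\lesssim\ell\dl/\Ld\le\ell/k^2.
\]

View $\psi$ as an operator in two ways, $H_1:\mathcal K\to E\otimes E$ and $H_2:E\to E\otimes\mathcal K$. By the product formula for Wick polynomials,
\[
\|Y\|^2_{\mathcal K}-\EE\|Y\|^2_{\mathcal K}=\mathcal I_4(H_1H_1^*)+4\,\mathcal I_2(H_2^*H_2).
\]
Hence $\mathrm{Var}\,\|Y\|_{\mathcal K}^2\lesssim(\|H_1\|_{\rm op}^2+\|H_2\|_{\rm op}^2)\|\psi\|^2$. Lemma \ref{LEM:A}(a) gives $\|H_1\|_{\rm op}^2\lesssim s\le1/\Ld$.

To bound $H_2$, enlarge $\mathcal K$ to $L^2(\T_L)$ and use \eqref{vertex}. Distinct input frequencies have orthogonal images. Each image has $O(\dl L)$ coefficients, of size $O(L^{-1/2}ks)$. So $\|H_2\|_{\rm op}^2\lesssim\dl k^2s^2\le1/\Ld$. Thus
\[
\mathrm{Var}\,\|Y\|_{\mathcal K}^2\lesssim\frac{\ell}{k^2\Ld}\le\frac1K\Big(\frac\ell{k^2}\Big)^2.
\]
By \eqref{hyper}, the $L^p$ norm of $\|Y\|_{\mathcal K}^2$ is $\lesssim\ell k^{-2}(1+p^2K^{-1/2})$. This is (G5), and the proof of Lemma \ref{LEM:good} is complete. \qed

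\end{document}
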